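\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Strichartz Estimates for Cubic Dispersion]
{Sharp Strichartz Estimates for Cubic Dispersion on the Two-Dimensional Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an integral binary cubic form with nonzero discriminant that cannot
be diagonalized over $\Q$. We prove the sharp Strichartz estimates on $\T^2$
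for the dispersion relation $P$, for every exponent $p\ge2$. For data with
frequencies $|k|\le N$, $P(k)\neq0$, the $L^p$ coefficient is
$O(N^\varepsilon)$ up to the scaling exponent $p=5$, and it is comparable to
$N^{1-5/p}$ for $p>5$. Decoupling for the underlying surface already loses a
power of $N$ for $p>4$. The theorem applies to the linear Zakharov--Kuznetsov
and Novikov--Veselov equations on all rational rectangular tori. The proof
combines a square function over residue classes, an $L^4$ extension estimate
over finite fields, and the divisor bound on conics.

We also obtain sharp bounds for additive energies and Weyl sums, and the sharp
$L^{10}_tL^5_x$ estimate for the periodic Airy equation.
\end{abstract}
\maketitle

\section{Introduction}

The theory of Strichartz estimates on tori began with two papers of Bourgain
\cite{B1,B2}, on the Schr\"odinger and KdV equations. In both cases he
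conjectured that the linear flow loses at most a factor $N^\varepsilon$ up to
the exponent given by scaling. For the Schr\"odinger equation, this was proved
by Bourgain and Demeter \cite{BD} as a consequence of $\ell^2$ decoupling.

\begin{itemize}
\item If $\widehat\phi$ is supported in $\{k\in\Z^d:|k|\le N\}$, then for
$p\ge2$ and $\varepsilon>0$,
\[
\|e^{it\Delta}\phi\|_{L^p([0,1]\times\T^d)}\lesssim_\varepsilon
N^\varepsilon\Bigl(1+N^{\frac d2-\frac{d+2}p}\Bigr)\|\phi\|_{L^2(\T^d)}.
\]
\end{itemize}

Decoupling is efficient here because the scale at which it separates single
frequencies matches the time period of the flow. In other periodic problems
arithmetic can give more. Wang \cite{W} recently exhibited this for
Schr\"odinger waves with frequencies in thin shells: he found the optimal
bilinear decoupling coefficient, and then proved a better bilinear Strichartz
estimate on square tori of dimension at least six.

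The gap between decoupling and the conjectured periodic estimates is most
familiar for equations of order three. For the Airy equation the scaling
exponent is $8$. Bourgain \cite{B2} proved the conjectured bound for $p\le6$.
It was later obtained for $p\ge14$ by Hu--Li \cite{HL}, for $p\ge12$ by
Lai--Ding \cite{LD}, and for $p\ge10$ by Hughes--Wooley \cite{HW}. Estimates
above the scaling exponent for other equations of higher order are given in
\cite{HH}. For the periodic Zakharov--Kuznetsov equation, a two-dimensional
analogue of KdV, see \cite{LPRT,KS}. We know of no polynomial dispersion
relation of degree greater than two for which the scaling exponent has been
reached. In this paper we reach it for cubic dispersion in two dimensions.

Fix a binary cubic form with integer coefficients and its discriminant,
\[
P(k)=c_0k_1^3+c_1k_1^2k_2+c_2k_1k_2^2+c_3k_2^3,
\]
\[
D=c_1^2c_2^2-4c_0c_2^3-4c_1^3c_3-27c_0^2c_3^2+18c_0c_1c_2c_3 .
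\]
For finitely supported $a:\Z^2\to\mathbb C$, put
\[
U_a(x,t):=\sum_{k\in\Z^2}a(k)\,e\bigl(k\cdot x+tP(k)\bigr),
\qquad (x,t)\in\T^2\times\T=\T^3,
\]
where $e(s)=e^{2\pi is}$ and $\T=\R/\Z$. Frequencies with $P(k)=0$ do not
evolve, so we work with
\[
\Omega_N:=\{k\in\Z^2:|k|\le N,\ P(k)\ne0\}.
\]
This omits only the origin if $P$ is irreducible, and at most three lines
otherwise. The analogue of Bourgain's conjectures is the following.

\begin{conj}\label{conj}
Let $D\neq0$ and $\supp a\subset\Omega_N$. Then, for every $\varepsilon>0$,
\begin{equation}\label{eq:critical}
\|U_a\|_{L^p(\T^3)}\lesssim_\varepsilon N^\varepsilon\|a\|_{\ell^2},
\qquad 2\le p\le5,
\end{equation}
and
\begin{equation}\label{eq:super}
\|U_a\|_{L^p(\T^3)}\lesssim_p N^{1-\frac5p}\|a\|_{\ell^2},\qquad p>5.
\end{equation}
\end{conj}

Our main result is as follows.

\begin{thm}\label{thm:main}
Conjecture~\ref{conj} holds whenever $-3D$ is not a perfect square.
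\end{thm}

\begin{rem}
For $D\neq0$, the number $-3D$ is a square exactly when $P$ is a rational
combination of the cubes of two rational linear forms. Thus the theorem covers
every form with $D\ne0$ that cannot be diagonalized over $\Q$, and in
particular every form with $D>0$.
\end{rem}

\begin{rem}
The exponent $5$ and the power in \eqref{eq:super} are optimal. In
Section~\ref{sec:sharp} we give the examples, and we also find the optimal
power of $N$ when the zeros of $P$ are allowed.

On a part of the surface $\{(\xi,P(\xi))\}$ with nonzero curvature,
$\ell^2$ decoupling into $N^{-1}$-caps costs at least $N^{1-4/p}$. At $p=5$,
Theorem~\ref{thm:main} therefore gains at least $N^{1/5-\varepsilon}$ over
the decoupling coefficient.
\end{rem}

The two standard equations with cubic dispersion in the plane are included.

\begin{coro}\label{coro:ZK}
Let $M=(\R/L_1\Z)\times(\R/L_2\Z)$ with $L_1/L_2\in\Q$. Let $u$ solve the
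linear Zakharov--Kuznetsov or Novikov--Veselov equation,
\[
\partial_tu+\partial_{x_1}\Delta u=0\qquad\text{or}\qquad
\partial_tu+\partial_{x_1}^3u-3\partial_{x_1}\partial_{x_2}^2u=0,
\]
with data $\phi$ satisfying $\int\phi\,dx_1=0$. Then, for every
$\varepsilon>0$,
\[
\|u\|_{L^5([0,1]\times M)}\lesssim_{\varepsilon,M}\|\phi\|_{H^\varepsilon(M)}.
\]
\end{coro}

\begin{proof}
After rescaling time, the symbols are $k_1(r^2k_1^2+s^2k_2^2)$ and
$k_1(r^2k_1^2-3s^2k_2^2)$, with positive integers $r,s$. The values of $-3D$
are $12(rs^3)^2$ and $-324(rs^3)^2$, and neither is a square. In both cases
the integer zeros form the line $k_1=0$. Apply \eqref{eq:critical} to each
dyadic block and sum.
\end{proof}

The method also gives a sharp estimate in one dimension.

\begin{thm}\label{thm:airy}
Let $2\le p\le5$ and $\frac3r+\frac1p=\frac12$. Then, for every
$\varepsilon>0$,
\[
\Bigl\|\sum_{|k|\le N}a(k)e(kx+k^3t)\Bigr\|_{L^r_t(\T;L^p_x(\T))}
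\lesssim_\varepsilon N^\varepsilon\|a\|_{\ell^2}.
\]
\end{thm}

\begin{rem}
By Cauchy--Schwarz in $t$, the case $(r,p)=(10,5)$ gives \eqref{eq:critical}
for diagonal forms $c_0k_1^3+c_3k_2^3$ and data $a(k)=a_1(k_1)a_2(k_2)$. We do
not prove Conjecture~\ref{conj} for diagonalizable forms and general data. Nor
do we prove Bourgain's $L^8$ conjecture, which is the point $(8,8)$ on the
scaling line in Theorem~\ref{thm:airy}. Our argument uses the integrality of
$P$ throughout and says nothing about general real coefficients.
\end{rem}

\begin{rem}
We describe the idea and its sources. As in \cite{B1,B2}, counting integer
points on conics gives an $L^4$ bound. We apply this count to the square
function over residue classes modulo $q$, and find that its variance is as
small as the mass of a single class. This smallness more than pays for passing
from the square function back to $U_a$ on each coset of $q^{-1}\Z^3$.

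Separating a square function from its mean is a form of the high--low method
of Guth--Maldague--Wang \cite{GMW}; see \cite{GLY,LY} for non-archimedean
versions. Our finite field estimate is the analogue of an $L^4$ bound of
Mockenhaupt--Tao \cite{MT} for the paraboloid. The removal of
$N^\varepsilon$ for $p>5$ follows the scheme of \cite{B1,KV,HH}.
\end{rem}

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:red} reduces the problem to frequency sets with few repeated
differences. Section~\ref{sec:frame} gives the framework for the $L^5$
estimate, and Section~\ref{sec:proof} proves its steps.
Section~\ref{sec:eps} proves \eqref{eq:super}. Sections~\ref{sec:sharp} and
\ref{sec:app} contain the examples and the applications.
Theorem~\ref{thm:airy} is proved in Appendix~\ref{sec:airy}.

\medskip\noindent\textbf{Notation.}
\begin{itemize}
\item $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means
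$X\lesssim Y\lesssim X$. Constants may depend on $P$, on $p$, and on the small
parameters $\varepsilon,\delta,\eta$. We always assume that $N$ is large in
terms of these.
\item For $k\in\Z^2$ we write $\widetilde k:=(k,P(k))\in\Z^3$, and we use the
same notation for residue classes. With $w=(x,t)$, we have
$U_a(w)=\sum_k a(k)e(\widetilde k\cdot w)$.
\item $G_q:=(q^{-1}\Z/\Z)^3\subset\T^3$, and $\mathbb E_{y\in G_q}$ is the
average over this group.
\end{itemize}

\section{Arithmetic reductions}\label{sec:red}

Until the end of Section~\ref{sec:app}, we assume that $-3D$ is not a square.
The Hessian of $P$ satisfies $\det\nabla^2P=-4H$, where
\[
H(\xi)=(c_1^2-3c_0c_2)\xi_1^2+(c_1c_2-9c_0c_3)\xi_1\xi_2
+(c_2^2-3c_1c_3)\xi_2^2
\]
has discriminant $-3D$. Call a prime $\ell>3$ \emph{admissible} if $-3D$ is a
quadratic nonresidue modulo $\ell$. The form $H$ has no nontrivial zero over
$\Q$, or over $\F_\ell$ for admissible $\ell$. Over each of these fields we
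have the following three facts.

First, for $\xi\ne0$ the quadratic form
\[
Q_\xi(z):=\xi\cdot\nabla P(z)=\tfrac12\,z\cdot\nabla^2P(\xi)z
\]
is nondegenerate. Second, since $\nabla^2P(v)v=2\nabla P(v)$,
\begin{equation}\label{eq:gradient}
\nabla P(v)\ne0\quad\text{for }v\ne0,\qquad v\cdot\nabla P(v)=3P(v).
\end{equation}
Third, Taylor's formula gives
\begin{equation}\label{eq:difference}
4\bigl(P(k)-P(k')\bigr)=Q_\xi(z)+P(\xi),\qquad \xi=k-k',\quad z=k+k'.
\end{equation}

We use two classical counting results.
\begin{itemize}
\item Let $Q$ be a nondegenerate integral binary quadratic form and let
$n\neq0$. If $n$ and the coefficients of $Q$ are $O(N^3)$, then $Q(z)=n$ has
$O(N^\varepsilon)$ integer solutions with $|z|\le2N$. This follows from
\cite[Lemma 3.5]{VW} after diagonalizing $Q$.
\item If $P$ is irreducible and $n\ne0$, then $P(v)=n$ has $O(3^{\nu(n)})$
primitive integer solutions, where $\nu(n)$ is the number of distinct prime
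factors of $n$ \cite{BS}. In particular, there are $O(|n|^\varepsilon)$ of
them.
\end{itemize}
The bound $O(|n|^\varepsilon)$ also holds for reducible $P$. Indeed, write
$P=LQ$ with integral forms of degrees one and two. Then $L(v)$ divides $n$,
and $Q$ is nonconstant on each line $L=\mathrm{const}\neq0$ because $D\ne0$.

By \eqref{eq:difference}, the representations of a given difference
$\widetilde k-\widetilde k'$ lie on a conic. The first count applies unless
\begin{equation}\label{eq:degenerate}
Q_{k-k'}(k+k')=0.
\end{equation}
This relation is symmetric in $k$ and $k'$. We show that it is sparse.

\begin{lemma}\label{lem:sparse}
For each $k\in\Omega_N$, there are $O(N^\varepsilon)$ points $k'\in\Z^2$
satisfying \eqref{eq:degenerate}.
\end{lemma}

\begin{proof}
Apart from $k'=-k$, we may write $k+k'=sv$ with $v$ primitive and $s\ge1$. Put
$g=\nabla P(v)$ and $n=P(v)$. Since $k-k'=2k-sv$, equation
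\eqref{eq:degenerate} becomes
\begin{equation}\label{eq:sv}
2k\cdot g=3sn .
\end{equation}
If $n=0$, then $k$ and $v$ are both orthogonal to the nonzero vector $g$. This
forces $P(k)=0$, which is excluded. Hence $n\ne0$, and $s$ is determined by
$v$.

By \eqref{eq:gradient} and \eqref{eq:sv}, $n$ divides both $v\cdot g$ and
$2k\cdot g$. By Cramer's rule, it divides both entries of $\det(2k,v)\,g$.
Since $v$ is primitive, the greatest common divisor of the entries of $g$
divides the resultant $\rho$ of $\partial_1P$ and $\partial_2P$. This is a
nonzero integer because $D\neq0$. Thus $n\mid\det(2\rho k,v)$.

Completing $v$ to a basis of $\Z^2$, we see that
$2\rho k\equiv\lambda v\pmod n$ for some integer $\lambda$. Therefore
\[
(2\rho)^3P(k)\equiv\lambda^3P(v)\equiv0\pmod n .
\]
The left side is nonzero and $O(N^3)$. So there are $O(N^\varepsilon)$ choices
of $n$, and $O(N^\varepsilon)$ choices of $v$ for each of them.
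\end{proof}

Fix a small $\delta>0$ and put $J:=\lceil2/\delta\rceil$.

\begin{prop}\label{prop:partition}
The set $\Omega_N$ can be partitioned into $O(N^\delta)$ sets $A$, each with
the following properties.
\begin{enumerate}
\item[(A1)] Every nonzero vector of $\Z^3$ has $O(N^\delta)$ representations
as $\widetilde k-\widetilde k'$ with $k,k'\in A$.
\item[(A2)] There are distinct admissible primes
$\ell_1,\dots,\ell_J\in[N^\delta,2N^\delta]$, none of which divides $P(k)$ for
any $k\in A$.
\end{enumerate}
\end{prop}

\begin{proof}
Join two distinct points of $\Omega_N$ if they satisfy \eqref{eq:degenerate}.
By Lemma~\ref{lem:sparse}, this graph has maximum degree $O(N^\delta)$, so it
has a proper coloring with $O(N^\delta)$ colors. Suppose that
$(\xi,\tau)=\widetilde k-\widetilde k'$ for distinct $k,k'$ of the same color.
Then $\xi\ne0$ and
\[
Q_\xi(k+k')=4\tau-P(\xi)\neq0 .
\]
The count on conics leaves $O(N^\delta)$ values of $k+k'$. Hence (A1) holds
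for every subset of a color class.

By the prime number theorem in arithmetic progressions, we can fix $3J$
admissible primes in $[N^\delta,2N^\delta]$. For $k\in\Omega_N$ we have
$0<|P(k)|\le N^4$, so at most $4/\delta\le2J$ of them divide $P(k)$. Split each
color class into at most $2^{3J}$ parts, according to which of these primes
divide $P(k)$. Each part satisfies (A2).
\end{proof}

By the triangle inequality and H\"older's inequality, and since $\delta$ is
arbitrary, \eqref{eq:critical} follows from the next statement.

\begin{prop}\label{prop:L5}
If $A\subset\Omega_N$ satisfies {\rm(A1)} and {\rm(A2)}, and
$\supp a\subset A$, then
$\|U_a\|_{L^5(\T^3)}\lesssim N^\delta\|a\|_{\ell^2}$.
\end{prop}

\section{Proof framework of Proposition \ref{prop:L5}}\label{sec:frame}

We state three steps, whose proofs are in Section~\ref{sec:proof}, and then
combine them. Assume $\|a\|_{\ell^2}\le1$, so that $|U_a|\le3N$. Set $q_0=1$
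and $q_j=\ell_1\cdots\ell_j$. For a class $\theta\in(\Z/q_j\Z)^2$, define
\[
U_\theta(w):=\sum_{k\in\theta}a(k)e(\widetilde k\cdot w),\qquad
S_j:=\Bigl(\sum_{\theta\bmod q_j}|U_\theta|^2\Bigr)^{1/2}.
\]
Since $P$ has integer coefficients,
\begin{equation}\label{eq:covariant}
U_\theta(w+y)=e(\widetilde\theta\cdot y)\,U_\theta(w),\qquad y\in G_{q_j}.
\end{equation}
In particular, $S_j$ is invariant under $G_{q_j}$. We call a class
\emph{occupied} if it meets $\supp a$.

\medskip\noindent\textbf{Step 1: Regularize the tree of residue classes.}
At the cost of a factor $O((\log N)^J)$ and an additive constant, we may assume
that there are numbers $1\le b_j\le4N^{2\delta}$, $1\le j\le J$, with the
following properties. Write $B_0=1$ and $B_j=b_1\cdots b_j$.
\begin{enumerate}
\item[(T1)] Each class modulo $q_{j-1}$ contains at most $b_j$ occupied
classes modulo $q_j$.
\item[(T2)] For $0\le j\le J$, each class $\theta$ modulo $q_j$ satisfies
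$\sum_{k\in\theta}|a(k)|^2\le2^J/B_j$.
\end{enumerate}

\medskip\noindent\textbf{Step 2: Estimate $U_a$ on each coset.}
For $0\le j\le J$ and every $w\in\T^3$,
\begin{equation}\label{eq:coset}
\mathbb E_{y\in G_{q_j}}|U_a(w+y)|^4\le15^J B_j^{1/2}S_j(w)^4 .
\end{equation}

\medskip\noindent\textbf{Step 3: Estimate the variance of the square function.}
For $0\le j\le J$,
\begin{equation}\label{eq:variance}
\int_{\T^3}\bigl(S_j^2-\|a\|_{\ell^2}^2\bigr)^2\lesssim N^\delta B_j^{-1}.
\end{equation}

\medskip\noindent\textbf{Step 4: Choose the modulus and sum the level sets.}
By (T1) and Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
|U_a|^2\le B_jS_j^2 .
\end{equation}
Since $q_J\ge N^2$, each class modulo $q_J$ contains at most one frequency.
Hence $S_J\le1$ and $|U_a|^2\le B_J$.

Let $2\le\alpha^2<B_J$, and let $j$ be the largest index with
$2B_j\le\alpha^2$. Then $j<J$ and $\alpha^2<2B_{j+1}\le8N^{2\delta}B_j$. By
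\eqref{eq:CS},
\[
\{|U_a|>\alpha\}\subset Y:=\{S_j^2>2\}.
\]
The set $Y$ is invariant under $G_{q_j}$, and
$S_j^2\le2(S_j^2-\|a\|_{\ell^2}^2)$ on $Y$. Thus \eqref{eq:coset} and
\eqref{eq:variance} give
\begin{equation}\label{eq:tail}
\int_{\{|U_a|>\alpha\}}|U_a|^4\le\int_Y|U_a|^4
\lesssim B_j^{1/2}\int_YS_j^4
\lesssim N^\delta B_j^{-1/2}\lesssim\frac{N^{2\delta}}\alpha .
\end{equation}
For $\alpha^2\ge B_J$ the left side vanishes, so the final bound holds for all
$\alpha\ge\sqrt2$. Taking $\alpha=\sqrt2$ gives
$\|U_a\|_{L^4}^4\lesssim N^{2\delta}$. Consequently,
\[
\int_{\T^3}|U_a|^5=\int_0^{3N}\int_{\{|U_a|>\alpha\}}|U_a|^4\,dw\,d\alpha
\lesssim N^{2\delta}\log N .
\]
After taking fifth roots and restoring the loss from Step 1, we obtain
Proposition~\ref{prop:L5}.

\section{Proof of the $L^5$ estimate}\label{sec:proof}

\noindent\textbf{Step 1: The regular tree.}
The frequencies with $|a(k)|<N^{-2}$ contribute $O(1)$ to $U_a$, and we
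discard them. For each remaining $k$, let
\[
\omega_j(k):=\sum_{k'\equiv k\bmod q_j}|a(k')|^2\in[N^{-4},1].
\]
The \emph{type} of $k$ is the sequence of powers of two $(m_1,\dots,m_J)$
defined by
\[
m_j\le\frac{\omega_{j-1}(k)}{\omega_j(k)}<2m_j .
\]
There are $O((\log N)^J)$ types, so it suffices to treat the restriction of
$a$ to one type. Put $b_j:=\min(2m_j,\ell_j^2)$.

A class modulo $q_j$ that contains a point of this type carries more than a
fraction $1/(2m_j)$ of the original mass of its class modulo $q_{j-1}$. The
latter class has $\ell_j^2$ subclasses in all. This proves (T1). Moreover,
$\omega_j(k)\le(m_1\cdots m_j)^{-1}\le2^j/B_j$, which proves (T2).

\medskip\noindent\textbf{Step 2: The estimate on cosets.}
We first treat a single prime.

\begin{lemma}\label{lem:field}
Let $\ell$ be admissible, and let $B\subset\F_\ell^2$ be a set of $m\ge1$
points on which $P$ does not vanish. For any coefficients $c$ supported in
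$B$,
\[
\mathbb E_{y\in G_\ell}\Bigl|\sum_{k\in B}c(k)e(\widetilde k\cdot y)\Bigr|^4
\le15\,m^{1/2}\|c\|_{\ell^2}^4 .
\]
\end{lemma}

\begin{proof}
Normalize $\|c\|_{\ell^2}=1$. By Plancherel and \eqref{eq:difference}, the left
side is at most
\[
1+\sum_{\xi\ne0}\sum_{\tau\in\F_\ell}
\Bigl(\sum_{k\in\Gamma_{\xi,\tau}}|c(k)c(k-\xi)|\Bigr)^2,
\]
where
\[
\Gamma_{\xi,\tau}:=\{k\in\F_\ell^2:Q_\xi(2k-\xi)=4\tau-P(\xi)\}.
\]
This is a conic with center $\xi/2$. If $4\tau\ne P(\xi)$, it is smooth and
absolutely irreducible. If $4\tau=P(\xi)$, it is a single point or a union of
two lines through $\xi/2$. We call the smooth conic, the point, or the two
lines the \emph{components} of $\Gamma_{\xi,\tau}$. The last sum is at most
\begin{equation}\label{eq:components}
1+2\sum_{\xi\neq0}\sum_\tau\ \sum_{\Gamma\text{ component of }\Gamma_{\xi,\tau}}
\Bigl(\sum_{k\in\Gamma}|c(k)c(k-\xi)|\Bigr)^2 .
\end{equation}

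We claim that a smooth conic or a line that meets $B$ is a component for at
most one pair $(\xi,\tau)$. A smooth conic, viewed as an algebraic curve,
determines its center, hence $\xi$, and then $\tau$. If a line $\Gamma$ with
direction $v$ is a component, then
\[
\xi/2\in\Gamma,\qquad \xi\cdot\nabla P(v)=0,\qquad 4\tau=P(\xi).
\]
If $P(v)\ne0$, then $v\cdot\nabla P(v)\ne0$, and these conditions determine
$(\xi,\tau)$. If $P(v)=0$, then \eqref{eq:gradient} shows that $\xi$ is
parallel to $v$. In that case $\Gamma=\F_\ell v$ lies in $\{P=0\}$ and misses
$B$. This proves the claim.

Call a component \emph{rich} if it contains more than $3m^{1/2}$ points of
$B$. For the other components we apply Cauchy--Schwarz. Each pair $(k,k-\xi)$
determines $\tau$ and occurs in at most two components. So these components
contribute at most $6m^{1/2}$ to the triple sum in \eqref{eq:components}.

Two distinct rich components have at most four common points, by B\'ezout's
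theorem. If there were $R=\lceil m^{1/2}\rceil$ of them, their union would
contain more than
\[
3Rm^{1/2}-2R(R-1)\ge Rm^{1/2}\ge m
\]
points of $B$, which is impossible. So there are fewer than $m^{1/2}$ rich
components. By the claim, each occurs once in \eqref{eq:components}, and by
Cauchy--Schwarz its term is at most $1$. Hence \eqref{eq:components} is at
most $1+14m^{1/2}$.
\end{proof}

We now show by induction on $j$ that
\begin{equation}\label{eq:tree}
\mathbb E_{y\in G_{q_j}}\Bigl|\sum_\theta c_\theta\,
e(\widetilde\theta\cdot y)\Bigr|^4
\le15^jB_j^{1/2}\Bigl(\sum_\theta|c_\theta|^2\Bigr)^2
\end{equation}
for all coefficients $c_\theta$ indexed by the occupied classes modulo $q_j$.
The case $j=0$ is trivial. For $j\geq1$, write $y=y'+y''$ with
$y'\in G_{q_{j-1}}$ and $y''\in G_{\ell_j}$. For each occupied class $\sigma$
modulo $q_{j-1}$, put
\[
C_\sigma(y''):=\sum_{\theta\subset\sigma}c_\theta\,
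e(\widetilde\theta\cdot y'').
\]
The sum in \eqref{eq:tree} equals
$\sum_\sigma C_\sigma(y'')e(\widetilde\sigma\cdot y')$. Apply the induction
hypothesis for fixed $y''$, and then Minkowski's inequality. The left side of
\eqref{eq:tree} is at most
\[
15^{j-1}B_{j-1}^{1/2}\,\mathbb E_{y''}
\Bigl(\sum_\sigma|C_\sigma(y'')|^2\Bigr)^2
\le15^{j-1}B_{j-1}^{1/2}
\Bigl(\sum_\sigma\bigl(\mathbb E_{y''}|C_\sigma(y'')|^4\bigr)^{1/2}\Bigr)^2 .
\]
The occupied classes $\theta\subset\sigma$ are distinct modulo $\ell_j$. There
are at most $b_j$ of them by (T1), and $P$ does not vanish on them modulo
$\ell_j$ by (A2). Lemma~\ref{lem:field} gives
\[
\mathbb E_{y''}|C_\sigma(y'')|^4\le15\,b_j^{1/2}
\Bigl(\sum_{\theta\subset\sigma}|c_\theta|^2\Bigr)^2,
\]
and \eqref{eq:tree} follows. In view of \eqref{eq:covariant}, the choice
$c_\theta=U_\theta(w)$ proves \eqref{eq:coset}.

\medskip\noindent\textbf{Step 3: The variance.}
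Expanding the square function, we have
\[
S_j(w)^2-\|a\|_{\ell^2}^2
=\sum_{\substack{k\equiv k'\bmod q_j\\k\ne k'}}
a(k)\overline{a(k')}\,e\bigl((\widetilde k-\widetilde k')\cdot w\bigr).
\]
By (A1), each frequency occurs $O(N^\delta)$ times on the right. Plancherel,
Cauchy--Schwarz and (T2) therefore give
\[
\int_{\T^3}\bigl(S_j^2-\|a\|_{\ell^2}^2\bigr)^2
\lesssim N^\delta\sum_{\theta\bmod q_j}
\Bigl(\sum_{k\in\theta}|a(k)|^2\Bigr)^2\le2^JN^\delta B_j^{-1}.
\]
This proves \eqref{eq:variance} and completes the proof of
\eqref{eq:critical}.

\section{Proof of the scale-invariant estimate}\label{sec:eps}

Choose $\psi\in C_c^\infty(\R^2)$ with $0\le\psi\le1$ and $\psi=1$ on the unit
ball. Set
\[
K(x,t):=\sum_{k\in\Z^2}\psi(k/N)\,e\bigl(k\cdot x+tP(k)\bigr).
\]
We need the following estimate of Hua \cite{Hua}.

\begin{itemize}
\item Let $\mathbb K$ be a number field with ring of integers $\mathcal O$ and
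different $\mathfrak d$. Let $\gamma_1,\gamma_3\in\mathbb K$ with
$\gamma_3\ne0$, and let $\mathfrak q$ be the denominator of the fractional
ideal $(\gamma_1,\gamma_3)\mathfrak d$. Then the mean of
$e(\Tr(\gamma_3z^3+\gamma_1z))$ over $z\in\mathcal O/\mathfrak q$ is
$O_{\mathbb K,\varepsilon}\bigl((\mathrm N\mathfrak q)^{-1/3+\varepsilon}\bigr)$.
\end{itemize}

\begin{lemma}\label{lem:kernel}
If $|K(x,t)|\ge N^{2-1/100}$, then there are coprime integers $r$ and $q\ge1$
such that
\[
|K(x,t)|\lesssim N^2\bigl(q+N^3|qt-r|\bigr)^{-2/3+\varepsilon}.
\]
\end{lemma}

\begin{proof}
Fix a primitive $v$ with $P(v)\ne0$, and split the sum into $O(N)$ lines
parallel to $v$. By partial summation, some cubic Weyl sum of length $O(N)$
with leading coefficient $tP(v)$ has size $\gtrsim N^{1-1/100}$. Choose coprime
$r',q'$ with $1\le q'\le N^{5/2}$ and $|q'tP(v)-r'|\le N^{-5/2}$. Weyl's
inequality \cite[Lemma 2.4]{V} bounds this sum by
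$O(N^{1+\varepsilon}(1/q'+N^{-1/2})^{1/4})$. Hence $q'\le N^{1/20}$, and
\[
t=\frac rq+\beta,\qquad (r,q)=1,\qquad q\lesssim N^{1/20},\qquad
|\beta|\le N^{-5/2}.
\]
Poisson summation gives
\[
K(x,t)=N^2\sum_{b\in\Z^2}\mathfrak S(b)\,I\bigl(N(x-b/q),N^3\beta\bigr),
\]
where
\[
\mathfrak S(b)=\frac1{q^2}\sum_{k\bmod q}e\Bigl(\frac{rP(k)+b\cdot k}q\Bigr),
\qquad I(u,\lambda)=\int_{\R^2}\psi(y)e\bigl(u\cdot y+\lambda P(y)\bigr)dy .
\]
The points $N(x-b/q)$ are $N/q$-separated, while $|N^3\beta|\le N^{1/2}$.
Integration by parts shows that all terms but one contribute $O(1)$ in total.
It remains to prove
\begin{equation}\label{eq:SI}
|\mathfrak S(b)|\lesssim q^{-2/3+\varepsilon},\qquad
|I(u,\lambda)|\lesssim(1+|\lambda|)^{-2/3}.
\end{equation}

A binary cubic form with $D\ne0$ is a linear combination of the cubes of the
two linear factors of its Hessian. Here these factors are conjugate over
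$\mathbb K=\Q(\sqrt{-3D})$. Thus $P(k)=\Tr(\gamma z(k)^3)$, where
$\gamma\in\mathbb K^\times$ and $z$ embeds $\Z^2$ as a subgroup of finite index
in $\mathcal O$. Detect this subgroup by additive characters. Then
$\mathfrak S(b)$ is a sum of $O(1)$ means as in Hua's estimate, with
$\gamma_3=r\gamma/q$. In each of them $\mathrm N\mathfrak q\gtrsim q^2$, which
proves the first bound.

If $\mathbb K$ is real, a real linear change of variables turns $P$ into
$y_1^3+y_2^3$. The second bound then follows from van der Corput's lemma in
each variable. If $\mathbb K$ is imaginary, then $\det\nabla^2P$ vanishes only
at the origin. By scaling and stationary phase, a smooth dyadic piece
$|y|\sim s$ contributes $O(s^2\min(1,(|\lambda|s^3)^{-1}))$, uniformly in $u$.
Summing over $s$ proves \eqref{eq:SI}.
\end{proof}

Fix $5<p<\infty$, the case $p=\infty$ being trivial. Choose $0<\eta<1$ with
$5+9\eta<p$, and put $h:=\lceil4/\eta\rceil+1$. Let $\|a\|_{\ell^2}=1$ and
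$E_\alpha:=\{|U_a|>\alpha\}$. We claim that, for $\kappa=\kappa(\eta)>0$
sufficiently small,
\begin{equation}\label{eq:large}
|E_\alpha|\lesssim N^{-5}(N/\alpha)^{5+9\eta},\qquad
N^{1-\kappa}\le\alpha\le3N .
\end{equation}

Let $f=\mathbf 1_{E_\alpha}U_a/|U_a|$. Cauchy--Schwarz gives
\begin{equation}\label{eq:TT}
\alpha^2|E_\alpha|^2\le|\langle U_a,f\rangle|^2
\le\sum_k\psi(k/N)|\widehat f(\widetilde k)|^2=\langle K*f,f\rangle .
\end{equation}
Put $R:=C_0(N/\alpha)^{3+\eta}$, where $C_0$ is a large constant. We take
$\kappa<1/300$ so small that $R^h\le N$ for large $N$. Choose a smooth
$\varphi$ with $\mathbf 1_{[-1,1]}\le\varphi\le\mathbf 1_{[-2,2]}$, and define
\[
\chi(t):=\sum_{q\le R}\ \sum_{\substack{r\in\Z\\(r,q)=1}}
\varphi\Bigl(\frac{N^3(qt-r)}R\Bigr).
\]
The summands have disjoint supports. Apply Lemma~\ref{lem:kernel} with
$(3+\eta)(2/3-\varepsilon)=2$. For $C_0$ large, it gives
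\begin{equation}\label{eq:minor}
|(1-\chi)K|\le\alpha^2/4 .
\end{equation}

Let $d_R(n)$ be the number of positive divisors of $n$ not exceeding $R$. A
Ramanujan sum modulo $q$ at $n$ has absolute value at most $(q,n)$. Therefore
\[
|\widehat\chi(n)|\lesssim\frac R{N^3}\Bigl(1+\frac{|n|}{N^3}\Bigr)^{-2}
\sum_{q\le R}\frac{(q,n)}q
\lesssim\frac{R\log R}{N^3}\Bigl(1+\frac{|n|}{N^3}\Bigr)^{-2}d_R(n).
\]
For $X\ge N^3$, the divisor bound gives
\[
\sum_{|n|\le X}d_R(n)^h\le\sum_{d_1,\dots,d_h\le R}
\Bigl(\frac{2X}{\operatorname{lcm}(d_1,\dots,d_h)}+1\Bigr)\lesssim XR .
\]
It follows that
\[
\sum_{n:\,d_R(n)>R^\eta}|\widehat\chi(n)|
\lesssim R^{2-\eta(h-1)}\log R\lesssim R^{-1}.
\]
We use $|\widehat f|\le|E_\alpha|$ for these $n$, and Plancherel for the
others. This yields
\begin{align*}
|\langle(\chi K)*f,f\rangle|
&\le\sum_{k,n}\psi(k/N)\,|\widehat\chi(n)|\,|\widehat f(k,P(k)+n)|^2\\
&\lesssim R^{1+2\eta}N^{-3}|E_\alpha|+N^2R^{-1}|E_\alpha|^2,
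\end{align*}
with constants independent of $C_0$. Since $N^2/R\le9\alpha^2/C_0$, the last
term can be absorbed into the left side of \eqref{eq:TT}. So can the
contribution of \eqref{eq:minor}. We obtain
$|E_\alpha|\lesssim R^{1+2\eta}N^{-3}\alpha^{-2}$, which implies
\eqref{eq:large}.

Finally, we combine \eqref{eq:large} with \eqref{eq:critical}, taking
$5\varepsilon<\kappa(p-5)$:
\[
\|U_a\|_{L^p}^p\lesssim N^{(1-\kappa)(p-5)}\|U_a\|_{L^5}^5
+\int_{N^{1-\kappa}}^{3N}\alpha^{p-1}|E_\alpha|\,d\alpha\lesssim N^{p-5}.
\]
This proves \eqref{eq:super} and completes the proof of
Theorem~\ref{thm:main}.

\section{Sharpness of the Strichartz estimates}\label{sec:sharp}

\noindent\textbf{First example: a single peak.}
Take $a=\mathbf 1_{\Omega_N}$, so that $\|a\|_{\ell^2}\sim N$. If
$|x|\le c/N$ and $|t|\le c/N^3$ with $c$ small, all phases are close to zero
and $|U_a|\gtrsim N^2$. This region has measure $\sim N^{-5}$. Hence
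\[
\|U_a\|_{L^p}\gtrsim N^{1-5/p}\|a\|_{\ell^2}.
\]
Thus \eqref{eq:super} is optimal, and \eqref{eq:critical} fails for $p>5$.

\medskip\noindent\textbf{Second example: a rational zero of $P$.}
If $P$ is reducible, choose a primitive $v$ with $P(v)=0$, and let $a$ be the
indicator of $\{k\in\Z v:|k|\le N\}$. Then $U_a$ is a Dirichlet kernel in
$v\cdot x$, so
\[
\|U_a\|_{L^p}\sim N^{1/2-1/p}\|a\|_{\ell^2},\qquad p\geq2.
\]
Conversely, $P$ has $O(N)$ integer zeros with $|k|\le N$. For any $a$ supported
on them, interpolation between $L^2$ and $L^\infty$ gives the same upper
bound. Together with Theorem~\ref{thm:main}, the two examples prove the
following.

\begin{coro}
Let $p\ge2$, and let $C_p(N)$ be the best constant in
$\|U_a\|_{L^p}\le C_p(N)\|a\|_{\ell^2}$ for $a$ supported in $\{|k|\le N\}$.
Then, up to a factor $O(N^\varepsilon)$,
\[
C_p(N)\sim\begin{cases}
1+N^{1-5/p},&P\text{ irreducible over }\Q,\\
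N^{1/2-1/p}+N^{1-5/p},&P\text{ reducible over }\Q.
\end{cases}
\]
For $p>5$ the factor $N^\varepsilon$ is not needed.
\end{coro}

\section{Applications}\label{sec:app}

\subsection{Additive energy on cubic surfaces}
For a finite $A\subset\Z^2$, let $E_s(A)$ be the number of solutions of
\[
\sum_{i=1}^s\bigl(k^{(i)}-l^{(i)}\bigr)=0,\qquad
\sum_{i=1}^s\bigl(P(k^{(i)})-P(l^{(i)})\bigr)=0,\qquad k^{(i)},l^{(i)}\in A .
\]

\begin{coro}
For every $A\subset\Omega_N$ and every integer $s\ge3$,
\[
E_s(A)\lesssim N^\varepsilon|A|^{2s-5/2},\qquad
|\widetilde A+\widetilde A+\widetilde A|\gtrsim N^{-\varepsilon}|A|^{5/2},
\]
where $\widetilde A=\{\widetilde k:k\in A\}$.
\end{coro}

\begin{proof}
For $a=\mathbf 1_A$ we have
$E_s(A)=\|U_a\|_{L^{2s}}^{2s}\le|A|^{2s-5}\|U_a\|_{L^5}^5$, and
\eqref{eq:critical} gives the first bound. The second follows from the
Cauchy--Schwarz inequality
$|A|^6\le|\widetilde A+\widetilde A+\widetilde A|\,E_3(A)$.
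\end{proof}

The sets $A=\Omega_{N'}$ with $N'\le N$ show that both exponents of $|A|$ are
optimal.

\subsection{Mean values of Weyl sums}

\begin{coro}
Let $W(x,t)=\sum_{|k|\le N}e(k\cdot x+tP(k))$. Then
\[
\int_{\T^3}|W|^5\lesssim N^{5+\varepsilon},\qquad
\int_{\T^3}|W|^p\sim N^{2p-5}\quad(p>5).
\]
\end{coro}

\begin{proof}
Apply Theorem~\ref{thm:main} to $a=\mathbf 1_{\Omega_N}$. The zeros of $P$
contribute $O(N^{p-1})$, which is smaller. The lower bound follows as in the
first example of Section~\ref{sec:sharp}.
\end{proof}

\appendix
\section{The Airy equation}\label{sec:airy}

We prove Theorem~\ref{thm:airy}. By interpolation with $L^\infty_tL^2_x$, it
suffices to take $(r,p)=(10,5)$. By symmetry we may assume
$\supp a\subset[1,N]$ and $\|a\|_{\ell^2}=1$. Write $u$ for the exponential
sum. We will show that, for $\alpha$ larger than an absolute constant,
\begin{equation}\label{eq:airy}
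\bigl\|\alpha^5\,|\{x:|u(x,t)|>2\alpha\}|\bigr\|_{L^2_t}\lesssim N^\varepsilon .
\end{equation}
Summing over dyadic $\alpha\le N^{1/2}$ then bounds the $L^2_t$ norm of
$\|u(\cdot,t)\|_{L^5_x}^5$, as required.

The frequencies with $|a(k)|>1/\alpha$ contribute at most $\alpha$ to $|u|$.
Let $b$ be the remaining part of $a$, and let $F$ be its exponential sum. Then
$\{|u|>2\alpha\}\subset\{|F|>\alpha\}$.

\medskip\noindent\textbf{The choice of a prime.}
The interval $[\alpha^2/4,\alpha^2/2]$ contains $\gtrsim\alpha^2/\log\alpha$
primes. A nonzero integer of size at most $N$ is divisible by
$O(\log N/\log\alpha)$ of them. By averaging, one of these primes $q>3$
satisfies
\[
\mu:=\sum_{\substack{k\equiv k'\bmod q\\k\ne k'}}|b(k)|^2|b(k')|^2
\lesssim\alpha^{-2}\log N .
\]
Let $S^2=\sum_{\theta\bmod q}|F_\theta|^2$, where $F_\theta$ is the part of $F$
with $k\equiv\theta$. Put $Y=\{S^2>2\}$. Since $|F|^2\le qS^2$, the set $Y$
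contains $\{|F|>\alpha\}$. Both $S$ and $Y$ are invariant under
$q^{-1}\Z^2$.

\medskip\noindent\textbf{The estimate on cosets.}
Define
\[
g(t)=\int_\T\mathbf 1_Y|F|^4\,dx,\qquad G(t)=\int_\T\mathbf 1_YS^4\,dx .
\]
The function $G$ has period $1/q$. The average of $|F|^2$ over
$x+q^{-1}\Z$ is $S^2$, and $|F|^2\le qS^2$. Hence $g\le qG$.

In $\F_q$, the equations $\theta_1+\theta_2=\theta_3+\theta_4$ and
$\theta_1^3+\theta_2^3=\theta_3^3+\theta_4^3$ force
$\{\theta_1,\theta_2\}=\{\theta_3,\theta_4\}$ or $\theta_1+\theta_2=0$. So the
average of $|F|^4$ over a coset of $q^{-1}\Z^2$ is at most $3S^4$. Therefore
the average of $g$ over $t+q^{-1}\Z$ is at most $3G(t)$. With
\[
V(t):=\int_\T\bigl(S^2-\|b\|_{\ell^2}^2\bigr)^2dx,
\]
we have $G\le4V$, and so
\begin{equation}\label{eq:g}
\int_\T g^2\le q\int_\T gG\le3q\int_\T G^2\le48q\int_\T V^2 .
\end{equation}

\medskip\noindent\textbf{The variance.}
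Plancherel in $x$ gives
\[
V(t)=\sum_{\substack{\xi\ne0\\q\mid\xi}}\sum_{k,l}
b(k+\xi)\overline{b(k)}\,\overline{b(l+\xi)}\,b(l)\,
e\bigl(3t\,\xi(k-l)(k+l+\xi)\bigr).
\]
The terms with $k=l$ sum to $\mu$. In all other terms the time frequency is
nonzero, because $k+l+\xi>0$. By the divisor bound, each such frequency arises
from $O(N^\varepsilon)$ triples $(\xi,k,l)$. Since $|b|\le1/\alpha$, we have
$\sum_l|b(l+\xi)b(l)|^2\le\alpha^{-2}$. Thus
\[
\int_\T V^2\lesssim\mu^2+N^\varepsilon\mu\,\alpha^{-2}
\lesssim N^{2\varepsilon}\alpha^{-4}.
\]
By \eqref{eq:g}, $\|g\|_{L^2}\lesssim N^\varepsilon/\alpha$. Since
$\alpha^4|\{x:|u(x,t)|>2\alpha\}|\le g(t)$, this proves \eqref{eq:airy} and
Theorem~\ref{thm:airy}. The choice $a=\mathbf 1_{[1,N]}$ shows that the
estimate fails whenever $\frac3r+\frac1p<\frac12$.

\end{document}
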